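\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\newcommand{\sd}{\mathbin{\triangle}}
\renewcommand{\labelenumi}{{\rm (\arabic{enumi})}}

\title{A Cost-Scaling Algorithm for\\ the Weighted Linear Delta-Matroid Parity Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the weighted parity problem on delta-matroids represented by alternating matrices.
Geelen, Iwata, and Murota (2003) solved the unweighted problem, and Iwata and Kobayashi (2017) solved the weighted problem for linear matroids.
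For the general weighted problem, Koana and Wahlstr\"om (2025) gave a randomized pseudopolynomial-time algorithm.
We give a deterministic polynomial-time algorithm.
It solves $O(n^5\log(nD))$ unweighted instances, where $n$ is the number of lines and $D$ is the largest absolute weight.
It also handles valuations defined by polynomial matrices, and thereby finds optimal node-disjoint $S$-paths under a tree metric given in unary.
The method combines cost scaling with a dual ascent on Lagrangian subspaces.
\end{abstract}

\section{Introduction}

Matroid parity is the standard common generalization of matching and matroid intersection; see \cite[Chapter 43]{Sch}.
Our subject is its extension to alternating matrices, the \emph{weighted linear delta-matroid parity problem (WLDP)}.
We are given a set $V$ partitioned into $n$ pairs called \emph{lines}, a weight $w(\ell)$ for each line $\ell$, an alternating matrix $A$ indexed by $V$ over a field $K$, and a set $X_0\subseteq V$.
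A set $X\subseteq V$ is \emph{feasible} if the principal submatrix $A[X\sd X_0]$ is nonsingular.
The feasible sets form a \emph{linear delta-matroid}~\cite{Bou}.
A union of lines is a \emph{parity set}, and its weight $w(X)$ is the total weight of these lines.
WLDP asks for a feasible parity set of minimum weight.
It includes weighted linear matroid parity and the weighted intersection of two linear delta-matroids.

Lov\'asz~\cite{Lov} solved the unweighted problem for linear matroids.
Geelen, Iwata, and Murota~\cite{GIM} did so for linear delta-matroids; see also \cite{GI}.
Weights turned out to be much harder.
For linear matroids, the first polynomial-time algorithm is the primal-dual algorithm of Iwata and Kobayashi~\cite{IK}.
For linear delta-matroids, Koana and Wahlstr\"om~\cite{KW}, responding to a question of Kakimura and Takamatsu~\cite{KT}, gave a randomized algorithm whose running time is polynomial in $n$ and the largest weight.
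To our knowledge, no algorithm polynomial in the bit length of the weights was known, even with randomization.

Hirai and Ikeda~\cite{HI} solved the minimum-cost node-capacitated multiflow problem by the following scheme.
A dual solution moves by unit steps on a tree-like discrete structure.
Each step comes from an unweighted problem, which is lifted to a doubled ground set.
This alone takes pseudopolynomial time, but a sensitivity theorem for a unit change of one cost allows cost scaling.
They also applied cost scaling to degrees of noncommutative determinants~\cite{HI2}.
Such degrees capture the \emph{fractional} relaxation of weighted linear matroid parity~\cite{HIOS}.

We show that this scheme can solve the parity problem itself.

\begin{theorem}\label{thm:main}
WLDP with integer weights of absolute value at most $D$ can be solved deterministically by $O(n^5\log(nD))$ calls to an algorithm for the unweighted problem on $O(n)$ elements, together with $\mathrm{poly}(n,\log D)$ further operations.
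In particular, it is solvable in deterministic polynomial time over finite fields and over $\mathbb{Q}$.
\end{theorem}

We prove this in a more general form.
For a polynomial or Laurent series $p$ in $t$, let $\ord p$ be its lowest exponent, with $\ord 0=\infty$.

\begin{theorem}\label{thm:val}
Let $A$ be an alternating matrix over $K[t]$ with entries of degree at most $d$.
Let the weights be rationals with common denominator $D$ and absolute value at most $M$.
Then a parity set $X$ minimizing
\[
\ord\Pf A[X\sd X_0]+w(X)
\]
can be found deterministically by $O(n^3d+n^5(M+\log(nD)))$ unweighted calls over $K$, together with $\mathrm{poly}(n,d,M,\log D)$ further operations.
\end{theorem}

Theorem~\ref{thm:main} is the case $d=0$ with the weights divided by $D$.
When $d>0$, the precision of the weights is arbitrary, but the bound is only pseudopolynomial in $M$.

The valuated form applies to path packing.
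Yamaguchi~\cite{Yam} reduced the shortest disjoint $S$-paths problem to weighted linear matroid parity.
Hirai and Pap~\cite{HP} let the profit of a path be a function $\mu$ of its two ends.
They showed that the \emph{edge}-disjoint problem is tractable if $\mu$ is the distance between balls in a tree, and NP-hard otherwise.
We obtain a node-disjoint counterpart of their positive result.
Here an \emph{$S$-path} joins two distinct terminals and contains no other terminal.

\begin{corollary}\label{cor:paths}
Let $G$ be a graph with terminal set $S$ and nonnegative rational edge costs $a$.
Let $\mathcal T$ be a tree with positive integer edge lengths of total length $\ell_0$.
Suppose that each $i\in S$ has a vertex $\varphi_i$ of $\mathcal T$ and an integer radius $r_i\ge0$, and let $\mu(i,j)=\max\{0,\dist(\varphi_i,\varphi_j)-r_i-r_j\}$.
Then node-disjoint $S$-paths maximizing the total profit $\mu$ minus the total cost can be found in deterministic time polynomial in the input size and $\ell_0$.
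\end{corollary}

Our proof represents $A$ by a Lagrangian subspace of a space with two coordinates for each element of $V$.
A unit dual step rescales this space by $t$ along another Lagrangian subspace.
Two difficulties arise that are absent from the half-integral setting of \cite{HI}:
\begin{itemize}
\item Parity creates odd obstructions, or blossoms. We must find them using only an unweighted algorithm, and shrink them without leaving our class of problems.
\item A changed weight may lie deep inside nested blossoms with exponentially large dual values. Unwinding these blossoms step by step is too slow.
\end{itemize}

For the first, we pass from a Lagrangian subspace to a neighboring one as long as the deficiency grows.
The subspace at which this stops is a direct sum whose summands give the blossoms (Proposition~\ref{prop:structure}).
For the second, we repair the blossoms in place, from the inside out.
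A determinant attached to each blossom bounds the number of its repairs, whatever happens further inside (Theorem~\ref{thm:sensitivity}).

Besides the scheme of \cite{HI}, we draw on several earlier ideas.
Proposition~\ref{prop:structure} is a form of the duality theorems in \cite{Lov,GI}, and its proof follows Lov\'asz's idea of projecting until the instance decomposes.
Nested blossoms are due to Edmonds~\cite{Edm}, and were combined with scaling by Gabow~\cite{Gab}.
Improving a degree bound through a rank test on leading coefficients is Murota's combinatorial relaxation~\cite{Mur}, which Hirai~\cite{Hir} interpreted as a descent on a building.
Truncation of power series during scaling appears in \cite{HI2}.

Section~\ref{sec:pre} collects the linear algebra and the unweighted theory.
Section~\ref{sec:alg} develops the algorithm and proves Theorems~\ref{thm:main} and~\ref{thm:val}.
Section~\ref{sec:proofs} contains the remaining proofs.

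\section{Preliminaries}\label{sec:pre}

A matrix is \emph{alternating} if it is skew-symmetric with zero diagonal.
Such a matrix has even rank, and has a nonsingular principal submatrix whose size is that rank.
The empty matrix is nonsingular.
Let $F=K((t))$.
A vector or matrix $x$ over $F$ is \emph{integral} if its entries lie in $K[[t]]$.
In this case $\bar x$ denotes its reduction modulo $t$.

\subsection{Lagrangian subspaces}

For a field $\mathbb F$, let $H=\mathbb F^N\oplus\mathbb F^N$ carry the quadratic form $q(\xi,\eta)=\xi\cdot\eta$.
Orthogonality refers to the nondegenerate bilinear form $\langle(\xi,\eta),(\xi',\eta')\rangle=\xi\cdot\eta'+\xi'\cdot\eta$.
A \emph{Lagrangian} is an $N$-dimensional subspace $L$ on which $q$ vanishes.
It satisfies $L^\perp=L$.
The following are Lagrangians, for $Y\subseteq\{1,\dots,N\}$ and $0\ne u\in\mathbb F^N$:
\begin{gather*}
E=\{\eta=0\},\qquad E^*=\{\xi=0\},\qquad \Lambda(u)=\{\xi\in\mathbb Fu,\ \eta\cdot u=0\},\\
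\Lambda_Y=\{\xi_v=0\ (v\notin Y),\ \eta_v=0\ (v\in Y)\}.
\end{gather*}

An \emph{isometry} is a linear map preserving $q$.
Examples are the \emph{swap} $\sigma_J$, which exchanges $\xi_v$ and $\eta_v$ for $v\in J$, and the \emph{shear} $\tau_S(\xi,\eta)=(\xi,\eta-S\xi)$ for an alternating $S$.
The inverse of an isometry $\gamma$ is $\sigma\gamma^\top\sigma$, where $\sigma$ swaps all coordinates.
An isometry $g$ with $gE=E$ has the form
\begin{equation}\label{eq:tri}
g=\begin{pmatrix}\Gamma&*\\0&\Gamma^{-\top}\end{pmatrix}.
\end{equation}

\begin{lemma}\label{lem:lag}
Let $L$ be a Lagrangian.
\begin{enumerate}
\item There are $J$ and an alternating $S$ with $\sigma_JL=\{(\xi,S\xi)\}$. Then $\tau_S\sigma_JL=E$, and $\dim(L\cap\Lambda_Y)$ is the nullity of $S[Y\sd J]$.
\item The Lagrangians form two \emph{families}. Two of them lie in the same family if and only if the dimension of their intersection is congruent to $N$ modulo $2$.
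\item A hyperplane $P$ of $L$ lies in exactly one other Lagrangian $L'$, the \emph{neighbor of $L$ through $P$}. For every Lagrangian $W$,
\[
\dim(W\cap L')=\dim(W\cap L)+\begin{cases}1&\text{if }W\cap L\subseteq P,\\-1&\text{otherwise.}\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a maximal set of coordinates $\xi_v$ that are independent on $L$, and let $J$ be the set of the other indices.
Suppose that $(\xi,\eta)\in L$ has $\xi_v=0$ for $v\notin J$ and $\eta_v=0$ for $v\in J$.
Then $\xi=0$ by maximality, and $\eta=0$ by orthogonality to $L$.
So $\sigma_JL$ is the graph of a matrix $S$, which is alternating because $q$ vanishes on it.
The rest follows from $\sigma_J\Lambda_Y=\Lambda_{Y\sd J}$.

(2) This is classical in every characteristic; see \cite[Chapter III]{Che}.

(3) The space $P^\perp/P$ is a hyperbolic plane, so $q$ vanishes on exactly two of its one-dimensional subspaces.
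Both dimensions in the formula exceed $\dim(W\cap P)$ by $0$ or $1$, and they have different parities by (2).
\end{proof}

\subsection{Unweighted parity and its dual}\label{sec:unw}

We use the following result as a black box.

\begin{theorem}[\cite{GIM}]\label{thm:gim}
Given an alternating matrix over a field, a set $X_0$, and a partition into lines, a feasible set $X$ minimizing the number of lines $\ell$ with $|\ell\cap X|=1$ can be found deterministically by polynomially many field operations.
\end{theorem}

Suppose that the coordinates of $H=K^N\oplus K^N$ are divided into \emph{blocks} $H_i=K^{N_i}\oplus K^{N_i}$ with $N_i\ge2$, and that a basis of each $K^{N_i}$ is given.
A \emph{choice} $u=(u_i)$ selects one vector from each basis.
Let $\Lambda(u)=\bigoplus_i\Lambda(u_i)$.
For a set $C$ of blocks, $H_C$ and $u_C$ denote the corresponding parts of $H$ and $u$.
The \emph{deficiency} of a Lagrangian $L$ is
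\[
\delta(L)=\min_u\dim(L\cap\Lambda(u)),
\]
and a minimizing choice is called \emph{optimal}.

\begin{lemma}\label{lem:choice}
An optimal choice can be found by one call to Theorem~\ref{thm:gim} on $2N$ elements.
\end{lemma}

\begin{proof}
By a change of coordinates $\Gamma\oplus\Gamma^{-\top}$ in each block, we may assume that the bases are standard.
Then the spaces $\Lambda(u)$ are the spaces $\Lambda_Y$ where $Y$ has one index in each block.
In the notation of Lemma~\ref{lem:lag}\,(1), the nullity of $S[Y\sd J]$ equals the minimum of $|X\sd Y|$ over all $X$ with $S[X\sd J]$ nonsingular.
The sets $Y$ also form a linear delta-matroid: take an alternating adjacency matrix of a star on each block, and let $X_0$ be the set of centers.
Apply Theorem~\ref{thm:gim} to the direct sum of the two delta-matroids, with the two copies of each index forming a line.
\end{proof}

The next proposition supplies both the direction of a dual step and the new blossoms.

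\begin{proposition}\label{prop:structure}
Given a Lagrangian $L$, we can find, by $O(N^2)$ unweighted calls, a Lagrangian $W$, a set $I$ of blocks, a partition $\mathcal C$ of the other blocks, and a list $\mathcal U$ of choices with the following properties.
\begin{enumerate}
\item $W=\bigoplus_{i\in I}E_i^*\oplus\bigoplus_{C\in\mathcal C}W_C$, where $E_i^*$ is the subspace $\{\xi=0\}$ of $H_i$ and $W_C$ is a Lagrangian of $H_C$.
\item For each $C\in\mathcal C$, the spaces $W_C\cap\Lambda(u_C)$ $(u\in\mathcal U)$ are one-dimensional and span $W_C$. If $C=\{i\}$, then $W_C\cap E_i^*=0$.
\item The number $\delta^*:=\sum_{i\in I}(N_i-1)+|\mathcal C|$ satisfies $\delta^*\ge\delta(L)+N-\dim(L\cap W)$.
\end{enumerate}
\end{proposition}

We prove it in Section~\ref{sec:pf-structure}.

\subsection{Pl\"ucker vectors over $K((t))$}

Let $L$ be a Lagrangian over $F$.
The reductions of its integral vectors form a Lagrangian $\bar L$ over $K$.
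If we choose $J$ for $\bar L$ by Lemma~\ref{lem:lag}\,(1), then $\sigma_JL$ is the graph of an integral matrix $S$.
Hence the \emph{integral} isometry $\tau_S\sigma_J$ maps $L$ to $E$.
Since principal submatrices of $S$ and $\bar S$ have even rank, we also have
\begin{equation}\label{eq:parity}
\dim(L\cap E)\equiv\dim(\bar L\cap E)\pmod 2.
\end{equation}

A \emph{Pl\"ucker vector} of $L$ is the wedge product $\lambda\in\bigwedge^NH$ of a basis of $L$.
We say that $\lambda$ \emph{represents} $L$.
Write the basis as the columns of a matrix with $\xi$-part $\Xi_1$ and $\eta$-part $\Xi_2$.
The coordinates of $\lambda$ are the maximal minors of this matrix.
If $\lambda$ is integral and $\bar\lambda\ne0$, then $\bar\lambda$ represents $\bar L$.
A coordinate has \emph{level} $k$ if it uses $k$ rows of $\Xi_1$.
Define
\[
\omega(\lambda)=\det\Xi_2,\qquad R(\lambda)=\Xi_1\adj\Xi_2 .
\]
Thus $\omega(\lambda)$ is the coordinate of level $0$, and it is nonzero exactly when $L\cap E=0$.
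The entries of $R(\lambda)$ are the coordinates of level $1$, up to sign.

For a linear map $\gamma$ of $H$, let $\gamma_*$ be the induced map on $\bigwedge^NH$.
Define
\[
\Delta(\xi,\eta)=(t\xi,\eta),\qquad \Theta=t^{-1}\Delta_* .
\]
The map $\Delta$ multiplies $q$ by $t$, so it sends Lagrangians to Lagrangians, and conjugation by it sends isometries to isometries.
The operator $\Theta$ multiplies the coordinates of level $k$ by $t^{k-1}$.

\begin{lemma}\label{lem:plu}
Let $\lambda$ be a Pl\"ucker vector of a Lagrangian $L$.
\begin{enumerate}
\item For $g$ as in \eqref{eq:tri}, we have $\omega(g_*\lambda)=\omega(\lambda)/\det\Gamma$. If $\omega(\lambda)=0$, then $R(\lambda)$ has rank at most one and $R(g_*\lambda)=\Gamma R(\lambda)\Gamma^\top/\det\Gamma$.
\item If $\lambda$ is integral and $\omega(\lambda)=0$, then $\Theta^z\lambda$ is integral for $z\ge0$.
\item If, in addition, $\bar\lambda\ne0$ and $\bar L\cap E$ is spanned by $(u,0)\neq0$, then $R(\bar\lambda)$ is a nonzero multiple of $uu^\top$, and the reduction of $\Theta^z\lambda$ represents $\Lambda(u)$ for $z\ge1$.
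\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use $\adj(\Gamma^{-\top}\Xi_2)=(\adj\Xi_2)\Gamma^\top/\det\Gamma$ and $\Xi_2\adj\Xi_2=\omega(\lambda)I$.
Part (2) is immediate.
For (3), write $\bar\lambda$ as the wedge product of $(u,0),(\xi_2,\eta_2),\dots,(\xi_N,\eta_N)$.
Then $\eta_2,\dots,\eta_N$ form a basis of $\{\eta\mid\eta\cdot u=0\}$.
So the only nonzero row of the adjugate is the first, and it is proportional to $u^\top$.
The reduction of $\Theta^z\lambda$ is the level-$1$ part of $\bar\lambda$, which is $(u,0)\wedge(0,\eta_2)\wedge\dots\wedge(0,\eta_N)$.
\end{proof}

For an integer $\kappa\ge0$, an isometry over $F$ is \emph{$\kappa$-small} if all its entries have order at least $-1$ and all its minors, of every size, have order at least $-\kappa$.

\begin{lemma}\label{lem:small}
Being $\kappa$-small is preserved under multiplication by integral isometries and under direct sums with an identity.
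If $g$ is $\kappa$-small and $gE=E$, then $\Delta^zg\Delta^{-z}$ is $\kappa$-small for $z\ge0$.
\end{lemma}

\begin{proof}
The first claim follows from the Cauchy--Binet formula.
For the second, a minor of $g$ with $k$ $\xi$-rows and $k'$ $\xi$-columns is multiplied by $t^{z(k-k')}$.
By \eqref{eq:tri}, it vanishes when $k<k'$.
\end{proof}

\section{Weighted parity problem}\label{sec:alg}

After restating the problem (Section~\ref{sec:form}), we define dual solutions (Section~\ref{sec:dual}) and show how to test and improve them (Section~\ref{sec:opt}).
We then state the sensitivity theorem (Section~\ref{sec:sens}) and apply scaling (Section~\ref{sec:scale}).

\subsection{Problem formulation}\label{sec:form}

A \emph{transversal} is a set containing exactly one element of each line.
Fix a transversal $Y_0$, and let $J_0=Y_0\sd X_0$.
The map $X\mapsto Y=X\sd Y_0$ is a bijection from parity sets to transversals.
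For each line $\ell$, assign $w(\ell)$ to its element outside $Y_0$ and $0$ to its other element, and subtract the smaller of these two numbers from both.
This gives weights $w\colon V\to[0,M]$ that vanish on at least one element of each line.
The task in Theorem~\ref{thm:val} is now to minimize
\[
f(Y)=\ord\det A[Y\sd J_0]+2\sum_{v\in Y}w(v)
\]
over all transversals $Y$.

\subsection{Duality}\label{sec:dual}

A \emph{blossom tree} is a rooted tree whose leaves are the lines, together with the data below.
A node other than the root and the leaves is a \emph{blossom}, and must have at least two children.
So there are at most $n-1$ blossoms.
Each node $B$ has the space $H_B=F^{N_B}\oplus F^{N_B}$ indexed by the $N_B$ elements of the lines below it.
The data are
\begin{itemize}
\item an integral isometry $h_B$ of $H_B$ for each non-leaf node $B$, and
\item an integer $z_B\ge1$ for each blossom $B$.
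\end{itemize}

For a transversal $Y$, we define Pl\"ucker vectors from the leaves upward.
Consider a leaf $\ell=\{v,v'\}$ with $v\in Y$.
Let $\lambda_\ell(Y)=(e_v,0)\wedge(0,e_{v'})$, which represents $\Lambda(e_v)$.
For the other nodes, let
\begin{equation}\label{eq:rec}
\pi_B(Y)=(h_B)_*\Bigl(\bigwedge_{i\text{ child of }B}\lambda_i(Y)\Bigr),\qquad
\lambda_B(Y)=\Theta^{z_B}\pi_B(Y),
\end{equation}
where the second definition applies only to blossoms.
These vectors depend only on the part of $Y$ below $B$.

Let $c$ be a function from transversals to $\mathbb Z\cup\{\infty\}$.
The tree is a \emph{dual solution for $c$ of value $\beta\in\mathbb Z$} if every transversal $Y$ satisfies:
\begin{itemize}
\item[(D1)] For each blossom $B$, the Lagrangian represented by $\pi_B(Y)$ meets $E$ in odd dimension.
\item[(D2)] $\ord\omega(\pi_{\mathrm{root}}(Y))=c(Y)-\beta$.
\end{itemize}

\begin{lemma}\label{lem:weak}
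Under {\rm(D1)}, all the vectors in \eqref{eq:rec} are integral.
Hence a dual solution of value $\beta$ satisfies $\beta\le\min c$.
\end{lemma}

\begin{proof}
By (D1), $\omega(\pi_B(Y))=0$ for each blossom.
Apply Lemma~\ref{lem:plu}\,(2) from the leaves upward, and then use (D2).
\end{proof}

A \emph{witness} of a blossom $B$ is a transversal $Y$ of the lines below $B$ such that $\bar\pi_B(Y)$ is nonzero and its Lagrangian meets $E$ in a one-dimensional space $K(u,0)$.
We call $u$ the \emph{direction} of the witness.
A blossom is \emph{certified} if we know $N_B$ witnesses whose directions form a basis.
A leaf $\{v,v'\}$ is always certified, with witnesses $\{v\},\{v'\}$ and directions $e_v,e_{v'}$.
By Lemma~\ref{lem:plu}\,(3), $\bar\lambda_B(Y)$ represents $\Lambda(u)$ for a witness $Y$ with direction $u$.
Thus a certified node looks to its parent like a single block of Section~\ref{sec:unw}.

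A dual solution is \emph{optimal} if its value is $\min c$ and all its blossoms are certified.

\subsection{Optimality via unweighted parity}\label{sec:opt}

Let $B$ be a non-leaf node of a dual solution, and suppose that all its proper descendants are certified.
Regard its children as blocks, with their directions as the bases.
Let $L=\bar h_B^{-1}E$.
A choice $u$ selects one witness for each child.
If $Y$ is the union of these witnesses, then $\bar\pi_B(Y)$ represents $\bar h_B\Lambda(u)$, which meets $E$ in $\bar h_B(L\cap\Lambda(u))$.

To \emph{test} $B$, apply Lemma~\ref{lem:choice} and Proposition~\ref{prop:structure} to $L$.
The test \emph{succeeds} in the following two cases.
\begin{itemize}
\item $B$ is the root and $\delta(L)=0$.
An optimal choice gives a transversal $Y$ with $\ord\omega(\pi_B(Y))=0$.
So $c(Y)=\beta$, and $Y$ minimizes $c$.
\item $B$ is a blossom and $\delta^*=1$.
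For any blossom, (D1) and \eqref{eq:parity} give $\delta(L)\ge1$.
So $W=L$ by Proposition~\ref{prop:structure}\,(3), and all the children form one class of $\mathcal C$.
By Proposition~\ref{prop:structure}\,(2), the list $\mathcal U$ provides witnesses that certify $B$.
\end{itemize}
If the test fails, then $\delta(L)\ge1$, and $\kappa:=\delta^*-1$ satisfies
\begin{equation}\label{eq:kappa}
\kappa\ge N_B-\dim(L\cap W),\qquad\text{and }\kappa\ge1\text{ if $B$ is a blossom.}
\end{equation}

In this case we modify the tree.
The following subroutine passes a change of coordinates up to the root.

\medskip\noindent\textbf{Adjust$(B,\gamma)$}, for an isometry $\gamma$ of $H_B$.
\begin{enumerate}
\item Replace $h_B$ by an integral isometry $\tau_S\sigma_J$ that maps $\gamma E$ to $E$. With this new $h_B$, let $g=h_B\gamma$.
\item If $B$ has a parent $B'$, call Adjust$\bigl(B',(\Delta^{z_B}g\Delta^{-z_B}\oplus\mathrm{id})\,h_{B'}^{-1}\bigr)$.
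\end{enumerate}

For each $C\in\mathcal C$, choose an isometry $m_C$ over $K$ with $m_CW_C=E$.
If $C=\{i\}$, then $W_C$ is the graph of an alternating matrix $S_i$ by Proposition~\ref{prop:structure}\,(2), and we take $m_C=\tau_{S_i}$.
Let $\sigma_I$ swap all the coordinates of the blocks in $I$.
Let $m$ act as $m_C$ on each $H_C$ and as $\sigma_I$ on the blocks in $I$, so that $mW=E$.

\medskip\noindent\textbf{Update$(B)$.}
\begin{enumerate}
\item For each blossom $i\in I$, decrease $z_i$ by one.
\item For each blossom $i$ with $\{i\}\in\mathcal C$, replace $h_i$ by $\tau_{t^{z_i}S_i}h_i$, and then increase $z_i$ by one.
\item For each $C\in\mathcal C$ with $|C|\ge2$, insert a new blossom with parent $B$, children $C$, isometry $m_C$, and $z$-value $1$.
\item If $B$ is a blossom, decrease $z_B$ by one. Call Adjust$(B,\sigma_I\Delta mh_B^{-1}\Delta^{-1})$.
\item Dissolve each blossom $i$ with $z_i=0$: attach its children to its parent $B'$, and replace $h_{B'}$ by $h_{B'}(h_i\oplus\mathrm{id})$.
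\end{enumerate}

\begin{lemma}\label{lem:update}
Suppose that the test of $B$ fails and Update$(B)$ is performed.
\begin{enumerate}
\item The result is a dual solution for $c$. Its value does not decrease, and it increases if $B$ is the root.
\item The new blossoms, and the remaining former proper descendants of $B$, are certified. Nodes that are neither ancestors nor descendants of $B$ are unaffected.
\item Let $B'$ be a remaining blossom that is $B$ or an ancestor of $B$. There is an invertible matrix $\Gamma$ with $\ord\det\Gamma\ge-\kappa$ such that, for every $Y$, the matrix $R=R(\pi_{B'}(Y))$ is replaced by $t^{-\kappa}\Gamma R\Gamma^\top/\det\Gamma$.
\end{enumerate}
\end{lemma}

Section~\ref{sec:pf-update} contains the proof.
Repeated updates at the root solve the case $w=0$.

\begin{proposition}\label{prop:start}
Let $c(Y)=\ord\det A[Y\sd J_0]$.
With at most $2nd$ updates, we obtain an optimal dual solution and a minimizer of $c$, or conclude that $c\equiv\infty$.
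\end{proposition}

\begin{proof}
Take the tree without blossoms and with $h_{\mathrm{root}}=\tau_A\sigma_{J_0}$.
Then $\omega(\pi_{\mathrm{root}}(Y))=\pm\det A[Y\sd J_0]$, so this is a dual solution of value $0$.
Test and update the root until the test succeeds.
Each update increases the value, and every finite value of $c$ is at most $2nd$.
If more than $2nd$ updates are called for, then $c\equiv\infty$ by Lemma~\ref{lem:weak}.
\end{proof}

\subsection{Sensitivity}\label{sec:sens}

Optimality can be restored after a unit change of one weight by a number of updates that is independent of the values $z_B$.

\begin{theorem}[Sensitivity]\label{thm:sensitivity}
Suppose that an optimal dual solution for $c$ is given.
Let $v\in V$, and let $c'(Y)=c(Y)+2$ if $v\in Y$ and $c'(Y)=c(Y)$ otherwise.
Then an optimal dual solution for $c'$ and a minimizer of $c'$ can be obtained by one call to Adjust and $O(n^2)$ tests and updates.
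\end{theorem}

We call this operation an \emph{increment} at $v$, and prove the theorem in Section~\ref{sec:pf-sens}.

So far we have treated power series as exact objects.
The next lemma lets us truncate them.
We say that the tree is known to \emph{precision $p$} if we know its shape, its witnesses, the integers $z_B$, and the matrices $h_B$ modulo $t^p$.

\begin{lemma}\label{lem:prec}
A test needs only precision $1$.
If $p\ge3n+2$, then an update, or the initial call to Adjust in an increment, can be carried out in $\mathrm{poly}(n,p)$ operations and lowers the precision by at most $3n$.
\end{lemma}

See Section~\ref{sec:pf-prec} for the proof.

\subsection{Cost scaling algorithm}\label{sec:scale}

In phase $k=0,1,\dots$, we compute an optimal dual solution for
\[
c_k(Y)=2^k\ord\det A[Y\sd J_0]+2\sum_{v\in Y}\lfloor2^kw(v)\rfloor .
\]

\begin{lemma}\label{lem:double}
In an optimal dual solution for $c$, substitute $t^2$ for $t$ in every $h_B$ and double every $z_B$.
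The result is an optimal dual solution for $2c$, and the precision is doubled.
\end{lemma}

\begin{proof}
Every vector in \eqref{eq:rec} undergoes the substitution $t\mapsto t^2$.
This preserves dimensions and reductions, and doubles all orders.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:val}]
In phase $0$, apply Proposition~\ref{prop:start}, and stop if no parity set is feasible.
Otherwise reach $c_0$ by at most $nM$ increments.
In phase $k\ge1$, apply Lemma~\ref{lem:double}, and pass from $2c_{k-1}$ to $c_k$ by at most $n$ increments.
Stop at the first $k$ with $2^k\ge nD$, and obtain a minimizer $Y$ of $c_k$ by testing the root.
Wherever $f$ is finite, we have $0\le2^kf-c_k<2n$.
Hence $f(Y)-\min f<2/D$.
The finite values of $f$ are multiples of $2/D$, so $Y$ minimizes $f$.

By Theorem~\ref{thm:sensitivity}, there are $O(nd+n^3(M+\log(nD)))$ tests and updates in total.
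Each test makes $O(n^2)$ unweighted calls.
By Lemma~\ref{lem:prec}, one phase loses at most $p_0=O(n^2d+n^4(M+1))$ in precision.
Start each phase with precision $2p_0+4$.
At least $p_0+4$ remains at its end, and Lemma~\ref{lem:double} restores the starting precision.
The integers $z_B$ have polynomial bit length.
This proves Theorem~\ref{thm:val}, and hence the first statement of Theorem~\ref{thm:main} and its case of finite fields.
The case of $\mathbb Q$ follows from the next remark.
\end{proof}

\begin{remark}
Over $\mathbb Q$, we control bit lengths by reducing modulo primes, as in \cite{IK}.
Clear the denominators of $A$, and let $Y^*$ be a minimizer with finite value.
The lowest nonzero coefficient of $\det A[Y^*\sd J_0]$ has at most $b$ bits, for a bound $b$ polynomial in the input size.
So one of the first $b+1$ primes does not divide it.
Reduction modulo a prime never decreases $f(Y)$, and for this prime it preserves $f(Y^*)$.
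Thus the best of the solutions computed over these $b+1$ prime fields is optimal over $\mathbb Q$.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Splitting a Lagrangian (Proof of Proposition~\ref{prop:structure})}\label{sec:pf-structure}

We allow tuples $y=(y_i)$ of nonzero vectors over any extension field of $K$, and extend scalars without changing notation.
Let $\Lambda^i(y)$ be obtained from $\Lambda(y)$ by replacing the $i$-th summand by $E_i^*$.
These two Lagrangians are neighbors, and $\Lambda^i(y)$ does not depend on $y_i$.
Hence all the $\Lambda(y)$ lie in one family.
For every Lagrangian $W$, Lemma~\ref{lem:lag}\,(3) gives
\begin{equation}\label{eq:oneblock}
\dim(W\cap\Lambda(y))=\dim(W\cap\Lambda^i(y))+
\begin{cases}1&\text{if $\eta_i\cdot y_i=0$ on $W\cap\Lambda^i(y)$},\\-1&\text{otherwise,}\end{cases}
\end{equation}
where $(\xi_i,\eta_i)$ denotes the component in $H_i$.
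If the second case holds for $y_i$, then it holds for some vector of the given basis.
So we can replace the $y_i$ by basis vectors, one at a time, without increasing the dimension.
Therefore, for $W$ defined over $K$,
\begin{equation}\label{eq:lower}
\dim(W\cap\Lambda(y))\ge\delta(W)\quad\text{for every }y.
\end{equation}
If $x$ is a tuple whose entries are independent indeterminates, then equality holds for $y=x$, because specialization cannot lower the dimension.

\paragraph{Construction.}
We maintain a Lagrangian $W$, initially $L$, and a nonempty list $\mathcal U$ of optimal choices for $W$.
Suppose that the spaces $W\cap\Lambda(u)$ $(u\in\mathcal U)$ lie in a hyperplane $P$ of $W$.
Let $W'$ be the neighbor of $W$ through $P$, and find an optimal choice $u'$ for $W'$.
By Lemma~\ref{lem:lag}\,(2) and (3), we have $\delta(W')=\delta(W)\pm1$.
\begin{itemize}
\item If $\delta(W')=\delta(W)+1$, replace $W$ by $W'$ and $\mathcal U$ by $\{u'\}$.
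\item Otherwise $u'$ is optimal for $W$, and $W\cap\Lambda(u')\not\subseteq P$. Add $u'$ to $\mathcal U$.
\end{itemize}
The deficiency is at most $N$, so there are at most $N$ replacements.
For each $W$ there are at most $N$ additions.
After $O(N^2)$ calls, the spaces $W\cap\Lambda(u)$ $(u\in\mathcal U)$ therefore span $W$.
Each replacement lowers $\dim(L\cap W)$ by at most one, so
\begin{equation}\label{eq:gain}
\delta(W)\ge\delta(L)+N-\dim(L\cap W).
\end{equation}

Fix this $W$, and let $Z=W\cap\Lambda(x)$ for the indeterminate tuple $x$.
We claim that
\begin{equation}\label{eq:span}
\text{every linear functional over $K$ that vanishes on $Z$ vanishes on $W$.}
\end{equation}
Otherwise $Z$ lies in a hyperplane $P$ of $W$ defined over $K$.
The neighbor $W'$ through $P$ then has $\delta(W')=\dim(W'\cap\Lambda(x))=\delta(W)+1$.
But some $u\in\mathcal U$ has $W\cap\Lambda(u)\not\subseteq P$, and hence $\dim(W'\cap\Lambda(u))=\delta(W)-1$, a contradiction.

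\paragraph{The blocks in $I$.}
Let $I$ be the set of blocks $i$ for which $\xi_i$ vanishes on $Z$.
For $i\in I$, it vanishes on $W$ by \eqref{eq:span}, so $E_i^*\subseteq W^\perp=W$.
Thus $W=\bigoplus_{i\in I}E_i^*\oplus W_0$, with $W_0$ supported on the other blocks.
The space $Z$ splits accordingly.
Its summand in $H_i$ has dimension $N_i-1$ for $i\in I$, and its summand in $W_0$ does not depend on $x_I$.

\paragraph{The other blocks.}
For $i\notin I$, let $Z_i=W\cap\Lambda^i(x)$.
Since $\xi_i$ does not vanish on $Z$, Lemma~\ref{lem:lag}\,(3) shows that $Z_i$ is the hyperplane $\{\xi_i=0\}$ of $Z$.
It has dimension $\delta(W)-1$.
Replace $x_i$ by an arbitrary nonzero vector $y_i$.
By \eqref{eq:lower}, the first case of \eqref{eq:oneblock} must occur.
As $y_i$ is arbitrary, $\eta_i$ vanishes on $Z_i$.
Hence $Z_i$ is the kernel of the projection of $Z$ to $H_i$, and it does not depend on $x_i$.

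Let $\mathcal C$ group the blocks $i\notin I$ according to the hyperplane $Z_i$.
For $C\in\mathcal C$, the projection of $Z$ to $H_C$ is one-dimensional.
It does not depend on $x_I$.
For $j\notin I\cup C$, it equals the projection of $Z_j$, so it does not depend on $x_j$ either.
It is therefore spanned by a polynomial vector $p_C(x_C)$.
Let $W_C\subseteq H_C$ be the $K$-span of the coefficient vectors of $p_C$.
By \eqref{eq:span}, the projection of $W$ to $H_C$ lies in $W_C$.

Let $x'$ be obtained from $x$ by replacing $x_C$ with new indeterminates $x'_C$.
Choose $\alpha\in Z$ and $\alpha'\in W\cap\Lambda(x')$ whose projections to $H_C$ are $p_C(x_C)$ and $p_C(x'_C)$.
Both vectors lie in $W$.
In each block $j\notin C$, both of their components lie in $\Lambda(x_j)$.
Hence
\[
0=\langle\alpha,\alpha'\rangle=\langle p_C(x_C),p_C(x'_C)\rangle .
\]
Comparing coefficients, we see that $W_C$ is orthogonal to itself.
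So it is orthogonal to $W$, and $W_C\subseteq W^\perp=W$.
This gives the direct sum in (1), and each $W_C$ is Lagrangian by counting dimensions.

The space $W_C\cap\Lambda(x_C)$ is spanned by $p_C(x_C)$.
Hence $\delta(W)=\delta^*$, and (3) is \eqref{eq:gain}.
For $u\in\mathcal U$, each $W_C\cap\Lambda(u_C)$ is nonzero by specialization.
It is one-dimensional because $\dim(W\cap\Lambda(u))=\delta^*$.
These spaces span $W_C$ by the construction of $\mathcal U$.
If $C=\{i\}$, then $W_C\cap E_i^*\subseteq Z_i$, so $W_C\cap E_i^*=0$.
This proves (2).

Finally, no $W_C$ splits over a proper partition of $C$.
Otherwise $p_C$ would lie in one summand, and its coefficients could not span $W_C$.
So the decomposition in (1) is the finest splitting of $W$ along the blocks, and it can be read from a reduced echelon basis of $W$.
\qed

\subsection{One dual step (Proof of Lemma~\ref{lem:update})}\label{sec:pf-update}

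We omit the argument $Y$, and mark objects after the change with a tilde.
All the scalars and matrices below are independent of $Y$.
We first describe the effect of Adjust.

\begin{lemma}\label{lem:adjust}
Let $\gamma$ be $\kappa$-small and $\varepsilon\in\{0,1\}$.
Suppose that the wedge product over the children of $B$ in \eqref{eq:rec} has been changed to $t^{-\kappa}\gamma_*\Theta^\varepsilon\pi_B$.
If $B$ is a blossom, suppose also that $\tilde z_B=z_B-\varepsilon\ge0$.
Then after Adjust$(B,\gamma)$,
\[
\tilde\pi_B=t^{-\kappa}g_*\Theta^\varepsilon\pi_B,\qquad
\tilde\pi_{B'}=t^{-\kappa}(g_{B'})_*\pi_{B'}\quad\text{for each proper ancestor }B',
\]
where $g$ and all the $g_{B'}$ are $\kappa$-small isometries fixing $E$.
The argument of each recursive call is also $\kappa$-small.
\end{lemma}

\begin{proof}
The first formula holds with $g=\tilde h_B\gamma$.
If $B$ is a blossom, then
\[
\tilde\lambda_B=\Theta^{\tilde z_B}\tilde\pi_B=t^{-\kappa}(\Delta^{\tilde z_B}g\Delta^{-\tilde z_B})_*\lambda_B .
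\]
At the parent $B'$, the old wedge product is $(h_{B'}^{-1})_*\pi_{B'}$.
So the new one is $t^{-\kappa}\gamma'_*\pi_{B'}$, where $\gamma'$ is the argument of the recursive call.
By Lemma~\ref{lem:small}, $\gamma'$ is $\kappa$-small.
Continue by induction with $\varepsilon=0$.
\end{proof}

Now consider Update$(B)$.
Steps (1)--(3) replace $\lambda_i$ by $\Theta^{-1}\lambda_i$ for $i\in I$, and replace $\bigwedge_{i\in C}\lambda_i$ by $\Theta(m_C)_*\bigwedge_{i\in C}\lambda_i$ for $C\in\mathcal C$.
For Step (2), this uses $\tau_S\Delta^z=\Delta^z\tau_{t^zS}$.
The description is also correct for leaves, whose vectors are fixed by $\Theta$ and by all shears.

On a block $i\in I$, the map $(\sigma_I\Delta m)_*$ multiplies the coordinates of level $k$ by $t^{N_i-k}$, so it equals $t^{N_i-1}\Theta^{-1}$.
On a class $C$, it equals $t\,\Theta(m_C)_*$.
Hence the new wedge product over the children of $B$ is
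\[
t^{-\delta^*}(\sigma_I\Delta mh_B^{-1})_*\pi_B=t^{-\kappa}\gamma_*\Theta\pi_B,
\qquad\gamma:=\sigma_I\Delta mh_B^{-1}\Delta^{-1}.
\]

We check that $\gamma$ is $\kappa$-small.
Since $m\bar h_B^{-1}E=mL$ and $mW=E$, the lower left block of $m\bar h_B^{-1}$ has rank $N_B-\dim(L\cap W)$.
This is at most $\kappa$ by \eqref{eq:kappa}.
Conjugation by $\Delta$ divides the lower left block by $t$ and keeps the other blocks integral.
So $\gamma$ is an integral matrix plus $t^{-1}$ times a matrix over $K$ of rank at most $\kappa$.
Such a matrix is $\kappa$-small.

Therefore Lemma~\ref{lem:adjust} applies with $\varepsilon=1$.
Step (5) does not change $\pi$ at any remaining node.
Write the isometries in Lemma~\ref{lem:adjust} in the form \eqref{eq:tri}.
Then $\ord\det\Gamma\ge-\kappa$, since $\det\Gamma$ is a minor.
As $\Theta$ fixes the coordinates of level $1$, Lemma~\ref{lem:plu}\,(1) gives (3).

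At the root, $\ord\omega$ drops by $\kappa+\ord\det\Gamma\ge0$, and by one more if $B$ is the root.
This gives (D2) and the claim on the value.

Condition (D1) is preserved at $B$ and its ancestors, because $\Delta$ and the isometries above fix $E$.
In Step (2), the shear fixes $E^*$, so it preserves the two families and hence (D1).
It reduces to the identity, so it also preserves the witnesses.
Step (1) does not change $\pi_i$.

Consider a new blossom $C$.
By Proposition~\ref{prop:structure}\,(2), the list $\mathcal U$ provides witnesses that certify it.
Each witness satisfies (D1) by \eqref{eq:parity}.
The Lagrangians of $\pi_C(Y)$, as $Y$ varies, are images of direct sums of leaf Lagrangians under one invertible linear map.
Any two of these direct sums meet in even dimension, and $N_C$ is even.
So they all lie in one family, and (D1) holds for every $Y$.

Lastly, suppose that $B$ is a blossom.
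It had at least two children and $\delta^*>1$, so $|I|+|\mathcal C|\ge2$.
Thus it keeps at least two children, and the result is a blossom tree.
\qed

\subsection{Proof of the sensitivity theorem (Theorem~\ref{thm:sensitivity})}\label{sec:pf-sens}

Let $\ell$ be the line containing $v$, and let $B_1,\dots,B_s$ be its proper ancestors, from the lowest up to the root $B_s$.
Temporarily multiply $\lambda_\ell(Y)$ by $t^2$ whenever $v\in Y$.
The vectors at the ancestors are multiplied by the same factor, and we denote them by $\pi^\circ_{B_j}(Y)$.
They satisfy (D1), and they satisfy (D2) for $c'$ with the old value $\min c$.

Let $\gamma_v$ be the isometry that divides $\xi_v$ by $t$ and multiplies $\eta_v$ by $t$.
It is $1$-small.
The map $t^{-1}(\gamma_v)_*$ turns the temporary leaf vectors back into the true ones.
Call Adjust$(B_1,\gamma_vh_{B_1}^{-1})$.
By Lemma~\ref{lem:adjust} with $\kappa=1$ and $\varepsilon=0$, we get $\pi_{B_j}=t^{-1}(g_j)_*\pi^\circ_{B_j}$ for $1$-small isometries $g_j$ fixing $E$.
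As in Section~\ref{sec:pf-update}, this is a dual solution for $c'$ of value at least $\min c$.
Only the blossoms $B_1,\dots,B_{s-1}$ may have lost their certificates.

For $j=1,\dots,s$ in turn, test and update $B_j$ until the test succeeds or $B_j$ is dissolved.
By Lemma~\ref{lem:update}\,(2), all the proper descendants of $B_j$ are certified whenever $B_j$ is tested.
Since $\min c'\le\min c+2$, there are at most two updates at the root.

It remains to count the updates at a blossom $B=B_j$.
Let $N=N_B$, and let $Y_1,\dots,Y_N$ be the witnesses of $B$ before the increment.
Define
\[
\Phi=\ord\det\sum_{i=1}^NR(\pi_B(Y_i)).
\]
By Lemma~\ref{lem:weak}, $\Phi\ge0$ as long as $B$ exists.
Before the increment, Lemma~\ref{lem:plu}\,(3) shows that the sum reduces to $\sum_ia_iu_iu_i^\top$, where $a_i\ne0$ and the $u_i$ form a basis.
So $\Phi=0$ at that time.

The $N$ summands have rank one, so multiplying one of them by a scalar multiplies the determinant by that scalar.
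Hence $\Phi\le2N$ for the temporary vectors $\pi^\circ_B$.

Every later change of the matrices $R(\pi_B(Y))$ has the form in Lemma~\ref{lem:update}\,(3) with $\kappa\ge1$.
This covers the initial call to Adjust and the updates at $B_1,\dots,B_j$.
With $a=\ord\det\Gamma\ge-\kappa$, such a change adds
\[
2a-N(\kappa+a)=-(N-2)(\kappa+a)-2\kappa\le-2
\]
to $\Phi$.
So there are at most $N\le2n$ updates at $B$.
As $s\le n$, the total is $O(n^2)$.
\qed

\subsection{Truncation (Proof of Lemma~\ref{lem:prec})}\label{sec:pf-prec}

A test uses only $\bar h_B$ and the witnesses.
Inverting an isometry only permutes its entries.
So, at precision $p$, the argument of the first call to Adjust is known modulo $t^{p-1}$.

Suppose that the argument $\gamma$ of a call is known modulo $t^r$, where $r\ge2$.
It is $\kappa$-small for some $\kappa$, so the entries of $\gamma$ and $\gamma^{-1}$ have order at least $-1$.
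Let $\Xi$ consist of the first $N_B$ columns of $\gamma$, which form a basis of $\gamma E$.
Write $\Xi=\Xi_0Q$, where $\Xi_0$ is integral and $\bar\Xi_0$ has full column rank.
The matrix $\Xi$ has a left inverse whose entries have order at least $-1$, so the same bound holds for $Q^{-1}$.
If $\Xi'\equiv\Xi\pmod{t^r}$ is our approximation, then
\[
\Xi'Q^{-1}\equiv\Xi_0\pmod{t^{r-1}}.
\]
Thus the column space of $\Xi'$ has the same reduction as $\gamma E$, which determines $J$.
It also determines the matrix $S$ modulo $t^{r-1}$.
Both are computed by Gaussian elimination over $K(t)$ with pivots of least order.

So the new $h_B$ is known modulo $t^{r-1}$.
The matrix $g$ and the argument of the next call are known modulo $t^{r-2}$.
There are at most $n$ calls, and the other steps multiply only integral matrices.
The total loss is at most $2n+1\le3n$.
\qed

\subsection{Disjoint paths under a tree metric (Proof of Corollary~\ref{cor:paths})}

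We adapt the standard reduction of $S$-paths to linear matroid parity \cite{Sch,Yam} by placing the terminals in $K[t]$.
By adding an isolated terminal, we may assume that $|S|$ is even.
We may also assume that all radii and edge costs are at most $\ell_0$.

Root $\mathcal T$.
Let $d_i$ be the depth of $\varphi_i$, and let $d_e$ be the depth of the upper end of an edge $e$ of $\mathcal T$.
In a prime field $K$ of polynomial size, choose distinct nonzero elements $b_e$ and $b_i$ for all edges $e$ of $\mathcal T$ and all terminals $i$.
Define
\[
\alpha_i=b_it^{2d_i}+\sum\{b_et^{2d_e}\mid e\text{ lies on the path from the root to }\varphi_i\}.
\]
For $i\ne j$, the order of $\alpha_i-\alpha_j$ is twice the depth of the lowest common ancestor of $\varphi_i$ and $\varphi_j$.
That is,
\begin{equation}\label{eq:tree}
\ord(\alpha_i-\alpha_j)=d_i+d_j-\dist(\varphi_i,\varphi_j).
\end{equation}

We construct a matrix $\Pi$ with two rows for each nonterminal node and one row for each terminal.
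For a nonterminal $v$, let $p_v,q_v$ be the unit vectors of its two rows.
For a terminal $i$, let $p_i$ be the unit vector of its row, and let $q_i=\alpha_ip_i$.
The columns of $\Pi$ form the following lines:
\begin{itemize}
\item $\{p_u-p_v,\ q_u-q_v\}$ of weight $a(uv)$, for each edge $uv$ of $G$;
\item $\{p_v,q_v\}$ of weight $0$, for each nonterminal $v$;
\item $\{p_i,p_j\}$ of weight $(d_i-r_i)+(d_j-r_j)$, for each pair of distinct terminals.
\end{itemize}
Choose lines of the last two kinds whose columns $X_0$ form an identity matrix, and write $\Pi=(I\ \ \Pi')$.
Let $A=\left(\begin{smallmatrix}0&\Pi'\\-\Pi'^\top&0\end{smallmatrix}\right)$.
Then $\Pf A[X\sd X_0]=\pm\det\Pi[X]$ if the column submatrix $\Pi[X]$ is square, and it is zero otherwise.

Let $X$ be a parity set with $\Pi[X]$ nonsingular, and let $U$ be the set of nodes covered by its lines of the last two kinds.
Expand the determinant along these unit columns.
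What remains is block diagonal, with one block for each component formed by the chosen edges on the nodes outside $U$.
An edge with one end in $U$ belongs to the block of its other end.

Suppose that a block has $k$ nodes, $k'$ terminals, and $e$ edges.
Then $2e=2k-k'$ and $e\ge k-1$, so $k'\in\{0,2\}$.
If $k'=0$, the block consists of two copies of an incidence matrix and has determinant $\pm1$.
If $k'=2$, its edges form a tree containing two terminals $i,j$.
Column operations turn this tree into a star centered at $i$, which shows that the determinant is $\pm(\alpha_i-\alpha_j)$.
By \eqref{eq:tree},
\[
\ord\det\Pi[X]+w(X)=\sum_{i\in S}(d_i-r_i)-\sum_{\{i,j\}}\bigl(\dist(\varphi_i,\varphi_j)-r_i-r_j\bigr)+a(X),
\]
where the second sum is over these trees and $a(X)$ is the cost of the chosen edges.

The trees contain node-disjoint $S$-paths of total cost at most $a(X)$.
Conversely, every family of node-disjoint $S$-paths gives such an $X$ with exactly its own edges: cover the unused nodes by lines of the last two kinds.
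A path with $\dist(\varphi_i,\varphi_j)\le r_i+r_j$ can be dropped without loss, so the truncation at zero in $\mu$ does not affect the optimum.
Hence a minimizer $X$ yields an optimal family.
Theorem~\ref{thm:val} applies with $d,M\le2\ell_0$.
\qed

\begin{thebibliography}{99}
\bibitem{Bou} A.~Bouchet, Representability of $\triangle$-matroids, \emph{Colloq. Math. Soc. J\'anos Bolyai} 52 (1988), 167--182.
\bibitem{Che} C.~Chevalley, \emph{The Algebraic Theory of Spinors}, Columbia University Press, 1954.
\bibitem{Edm} J.~Edmonds, Maximum matching and a polyhedron with $0,1$-vertices, \emph{J. Res. Nat. Bur. Standards} 69B (1965), 125--130.
\bibitem{Gab} H.~N. Gabow, A scaling algorithm for weighted matching on general graphs, \emph{Proc. FOCS} 1985, 90--100.
\bibitem{GI} J.~Geelen and S.~Iwata, Matroid matching via mixed skew-symmetric matrices, \emph{Combinatorica} 25 (2005), 187--215.
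\bibitem{GIM} J.~F. Geelen, S.~Iwata, and K.~Murota, The linear delta-matroid parity problem, \emph{J. Combin. Theory Ser. B} 88 (2003), 377--398.
\bibitem{Hir} H.~Hirai, Computing the degree of determinants via discrete convex optimization on Euclidean buildings, \emph{SIAM J. Appl. Algebra Geom.} 3 (2019), 523--557.
\bibitem{HI} H.~Hirai and M.~Ikeda, A cost-scaling algorithm for minimum-cost node-capacitated multiflow problem, arXiv:1909.01599, 2019.
\bibitem{HI2} H.~Hirai and M.~Ikeda, A cost-scaling algorithm for computing the degree of determinants, \emph{Comput. Complexity} 31 (2022).
\bibitem{HIOS} H.~Hirai, Y.~Iwamasa, T.~Oki, and T.~Soma, Algebraic combinatorial optimization on the degree of determinants of noncommutative symbolic matrices, arXiv:2310.15502, 2023.
\bibitem{HP} H.~Hirai and G.~Pap, Tree metrics and edge-disjoint $S$-paths, \emph{Math. Program.} 147 (2014), 81--123.
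\bibitem{IK} S.~Iwata and Y.~Kobayashi, A weighted linear matroid parity algorithm, \emph{Proc. STOC} 2017; \emph{SIAM J. Comput.} 51 (2022).
\bibitem{KT} N.~Kakimura and M.~Takamatsu, Matching problems with delta-matroid constraints, \emph{SIAM J. Discrete Math.} 28 (2014), 942--961.
\bibitem{KW} T.~Koana and M.~Wahlstr\"om, Faster algorithms on linear delta-matroids, \emph{Proc. STACS} 2025.
\bibitem{Lov} L.~Lov\'asz, Matroid matching and some applications, \emph{J. Combin. Theory Ser. B} 28 (1980), 208--236.
\bibitem{Mur} K.~Murota, Computing the degree of determinants via combinatorial relaxation, \emph{SIAM J. Comput.} 24 (1995), 765--796.
\bibitem{Sch} A.~Schrijver, \emph{Combinatorial Optimization: Polyhedra and Efficiency}, Springer, 2003.
\bibitem{Yam} Y.~Yamaguchi, Shortest disjoint $\mathcal S$-paths via weighted linear matroid parity, \emph{Proc. ISAAC} 2016.
\end{thebibliography}

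\end{document}
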